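\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\begin{document}
\title[Positive entropy on blowups of threefolds]{Positive entropy on blowups of Fano threefolds and of threefolds with Picard number $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X_0$ be a smooth projective threefold which is Fano or has Picard number $1$. We determine exactly when a finite sequence of blowups along smooth centers, starting from $X_0$, can produce an automorphism of positive entropy. In Picard number $1$ this happens only for $\PP^3$ and the quadric. Among the $105$ families of Fano threefolds, it happens for every member of $28$ families and for no member of the other $77$. All such automorphisms preserve a fibration in rational curves over a rational surface.

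The obstruction is a monotonicity property of the class $c_1^2-2c_2$, which holds without any assumption on the centers.
\end{abstract}
\maketitle

\section{Introduction}

Blowups of $\PP^2$ are a rich source of automorphisms of positive entropy (Bedford--Kim \cite{BK}, McMullen \cite{McM}, Blanc \cite{Bl}, Uehara \cite{Ue}). Bedford asked whether such automorphisms also exist on blowups of $\PP^3$, and Truong \cite{Tr} studied this problem for a larger class of starting threefolds. We work over $\mathbb{C}$. Threefolds are smooth and projective, and a \emph{blowup} of a threefold is the result of a finite sequence of blowups at points and smooth irreducible curves.

{\bf Question.} Let $X_0$ be a threefold which is Fano or has Picard number $1$. When does some blowup of $X_0$ have an automorphism of positive entropy?

In this paper we answer the question for every such $X_0$.

We first recall the dynamical degrees of an automorphism $f$ of a threefold $X$. Let $N^1(X)$ and $N_1(X)$ be the real vector spaces of divisors and of curves modulo numerical equivalence. Then $\lambda_1(f)$ and $\lambda_2(f)$ are the spectral radii of $f^*$ on $N^1(X)$ and on $N_1(X)$. We have $\lambda_2(f)=\lambda_1(f^{-1})$, and the Gromov--Yomdin theorem gives $h_{top}(f)=\log\max\{\lambda_1(f),\lambda_2(f)\}$. When the entropy is positive, both degrees exceed $1$.

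For blowups of the threefolds in the question, Truong \cite{Tr} proved $\lambda_1(f)=\lambda_2(f)$ under numerical conditions on the centers, and $h_{top}(f)=0$ under other such conditions. Lesieutre \cite{Le} showed that all automorphisms of positive entropy on these blowups are imprimitive, which gives $\lambda_1(f)=\lambda_2(f)$ unconditionally. The results of Bayraktar--Cantat \cite{BC} and Lesieutre--Litt \cite{LL} concern centers of codimension at least $3$. These works do not decide the question for any Fano threefold of Picard number $1$.

As in \cite{Tr}, we start from a nef eigenclass $\zeta$ with $\zeta^2=0$ and $\zeta.c_1^2=\zeta.c_2=0$. The new point is that, if the last exceptional divisor is not periodic, then $\zeta.D.D'\geq0$ for \emph{all} effective divisors $D,D'$. This property survives every blowdown, and it forces the intersection of $\zeta$ with
\[p(X):=c_1(X)^2-2c_2(X)\]
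to be non-decreasing under blowdowns. We obtain the following constraint.

\begin{theorem}\label{T:constraint}
Let $X$ be a blowup of an arbitrary threefold $X_0$. Let $f\in Aut(X)$ have positive entropy, and assume that no iterate of $f$ descends to an automorphism of $X_0$. Then $\lambda_1(f)=\lambda_2(f)$, the class $K_{X_0}$ is not pseudo-effective, and $X_0$ has a nef class $\xi$ such that:

1) $\xi^2\neq0$, and $\xi.D.D'\geq0$ for all effective divisors $D,D'$;

2) $\xi.p(X_0)\geq0$, with equality if and only if $\xi^3=0$.
\end{theorem}

\begin{condition}
A threefold satisfies Condition Z if every automorphism of every one of its blowups has zero entropy.
\end{condition}

By definition, Condition Z passes to all blowups. The next two theorems are the main results. We denote by $Q\subset\PP^4$ the smooth quadric.

\begin{theorem}\label{T:rho1}
A threefold of Picard number $1$ has a blowup with an automorphism of positive entropy if and only if it is $\PP^3$ or $Q$.
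\end{theorem}

For Fano threefolds we use the classification of Iskovskikh and Mori--Mukai \cite{IP,MM}, numbered as in \cite{Fa}.

\begin{theorem}\label{T:fano}
A Fano threefold has a blowup with an automorphism of positive entropy if and only if it belongs to one of the following $28$ families.
\begin{center}\upshape
\begin{tabular}{l|l}
1-16, 1-17 & $Q$, $\PP^3$\\
2-27, 2-30, 2-33, 2-35 & $\PP^3$ blown up in a twisted cubic, conic, line, point\\
3-25, 3-26 & $\PP^3$ blown up in two lines, in a line and a point\\
3-29 & 2-35 blown up in a line of the exceptional plane\\
2-31, 3-19 & $Q$ blown up in a line, in two points\\
2-24, 2-32 & divisors of degree $(1,2)$, $(1,1)$ in $\PP^2\times\PP^2$\\
3-24 & 2-32 blown up in a fiber of a projection\\
3-17 & divisors of degree $(1,1,1)$ in $\PP^1\times\PP^1\times\PP^2$\\
2-36, 3-31 & $\PP_{\PP^2}(\OO\oplus\OO(2))$, $\PP_{\PP^1\times\PP^1}(\OO\oplus\OO(1,1))$\\
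4-11 & $\PP^1\times\mathbb{F}_1$ blown up in $\{pt\}\times(\text{the $(-1)$-curve})$\\
2-34, 3-27, 3-28, 4-10, 5-3, & the products of $\PP^1$ with a del Pezzo surface\\
\quad 6-1, 7-1, 8-1, 9-1, 10-1 &
\end{tabular}
\end{center}
\end{theorem}

Thus Condition Z holds for all hypersurfaces of degree at least $3$ in $\PP^4$. It also holds for many rational threefolds, such as intersections of two quadrics and the toric threefold 3-30. On the other side, the case $X_0=\PP^3$ says that the answer to Bedford's question is positive.

For $\PP^3$ and $Q$ we can also say which curve must be blown up first.

\begin{theorem}\label{T:first}
Let $X_0$ be $\PP^3$ or $Q$, and let $X\to X_0$ be a blowup with an automorphism of positive entropy. Then some center is not mapped to a point of $X_0$. The first such center is disjoint from the earlier exceptional divisors. It is a line, a conic or a twisted cubic if $X_0=\PP^3$, and a line if $X_0=Q$.
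\end{theorem}

All four cases occur, by Theorem \ref{T:fano}. Theorem \ref{T:first} extends \cite[Theorem 3]{Tr}, on blowups of points of $\PP^3$ and of the lines joining them: as soon as one such line is blown up, no further blowups can create positive entropy.

Our last result describes the automorphisms themselves.

\begin{theorem}\label{T:structure}
Let $X$ be a blowup of a threefold which is Fano or has Picard number $1$, and let $f\in Aut(X)$ have positive entropy. Then there are a smooth projective rational surface $S$, an automorphism $g$ of $S$, and a dominant rational map $\phi:X\dashrightarrow S$ whose general fiber is a rational curve, such that $\phi\circ f=g\circ\phi$ and $h_{top}(f)=h_{top}(g)$.
\end{theorem}

Conversely, such an $S$ is a blowup of $\PP^2$ by a theorem of Nagata, so $\PP^1\times S$ is a blowup of $\PP^1\times\PP^2$. Hence the entropies occurring on blowups of Fano threefolds are exactly those of rational surface automorphisms, which were determined by Uehara \cite{Ue}.

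Section \ref{S:prelim} contains preliminaries. In Section \ref{S:proofs} we prove Theorems \ref{T:constraint} and \ref{T:first} and the ``only if'' parts of Theorems \ref{T:rho1} and \ref{T:fano}. The examples proving the ``if'' parts are in Section \ref{S:examples}. In Section \ref{S:application} we apply the classification to prove Theorem \ref{T:structure}.

\section{Preliminaries on nef classes and blowups}\label{S:prelim}

We use the same symbol for a class and for its pullback to a blowup.

\subsection{Admissible classes}
For $\zeta\in N^1(X)$ put $q_\zeta(D,D')=\zeta.D.D'$. If $A$ is ample, then $q_A$ has signature $(1,\rho(X)-1)$ by the Hodge index theorem. This has two consequences.

(H1) If $\zeta$ is nef, then $q_\zeta$ has at most one positive eigenvalue.

(H2) If $\zeta\neq0$, $\zeta^2=0$, $\zeta.D=0$ and $A.D^2\geq0$, then $D\in\RR\zeta$.

We call $\zeta$ \emph{admissible} if it is nef and $\zeta.D.D'\geq0$ for all effective divisors $D,D'$, the case $D=D'$ included.

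\begin{lemma}\label{L:hodge}
Let $\zeta$ be admissible and let $D$ be an effective divisor.

a) If $\zeta.H^2>0$ and $\zeta.H.D=0$ for some class $H$, then $\zeta.D=0$.

b) If $D$ is a smooth surface and $-D|_D$ is ample, then $\zeta|_D=0$.
\end{lemma}
\begin{proof}
a) By (H1), $q_\zeta$ is negative semidefinite on $H^\perp$. As $q_\zeta(D,D)\geq0$, the class $D$ is orthogonal to $H^\perp$. It is also orthogonal to $H$.

b) The nef class $\zeta|_D$ has non-positive intersection with an ample class.
\end{proof}

\subsection{The class $p(X)$}
The class $p=2\,\mathrm{ch}_2$ is additive in exact sequences, and equals $L^2$ for a line bundle $L$. This gives the following standard formulas. See Araujo--Castravet \cite{AC}, where the positivity of $\mathrm{ch}_2$ on Fano threefolds is studied for a different purpose.

If $X$ is a smooth divisor in a manifold $P$, then $p(X)=(p(P)-X^2)|_X$. In particular $H.p(\PP^3)=4$ and $H.p(Q)=2$ for the hyperplane class $H$. If $X\to Y$ is a double cover branched along a smooth member of $|2L|$, then $p(X)$ is the pullback of $p(Y)-3L^2$. If $\mathcal{V}$ is a rank $2$ bundle on a surface $T$, and $\ell$ is a fiber of $\PP(\mathcal{V})\to T$, then
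\begin{equation}\label{E:bundle}
p(\PP(\mathcal{V}))=\big(p(T)+c_1(\mathcal{V})^2-4c_2(\mathcal{V})\big)\,\ell .
\end{equation}
Here $p(\PP^2)=3$ and $p(\PP^1\times\PP^1)=0$.

\subsection{Blowup at a point or along a smooth curve}
Let $X\to Y$ be the blowup of one center $C$, with exceptional divisor $E$. If $C$ is a point, then $E^3=1$ and $p(X)=p(Y)+4E^2$. In this case we put $\gamma=0$ and $D.C=0$ for all $D$. If $C$ is a curve of genus $g(C)$, we put $\gamma=c_1(Y).C+2g(C)-2$. The blowup formulas (see \cite[Section 2]{Tr}) then give, for $D,D'\in N^1(Y)$,
\[D.D'.E=0,\quad D.E^2=-D.C,\quad E^3=-\gamma,\quad p(X)=p(Y)+E^2-2C.\]

\begin{lemma}\label{L:step}
Let $\zeta=\xi-\alpha E$ be admissible on $X$, where $\xi\in N^1(Y)$. Put
\[x=\xi.C,\qquad y=\alpha\gamma,\qquad \delta=3x-y.\]

a) We have $\alpha\geq0$, and $\alpha=0$ if $C$ is a point.

b) We have $0\leq x\leq y\leq2x$. Hence $x\leq\delta\leq2x$, and $x>0$ implies $\alpha>0$.

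c) The class $\xi$ is admissible on $Y$.

d) For all $D\in N^1(Y)$,
\begin{align*}
\xi.p(Y)&=\zeta.p(X)+\delta, & \xi^3&=\zeta^3+\alpha^2\delta,\\
\xi^2.D&=\zeta^2.D+\alpha^2D.C, & \zeta.E.D&=\alpha D.C.
\end{align*}
\end{lemma}
\begin{proof}
Intersecting $\zeta$ with a contracted curve gives $\alpha\geq0$. If $C$ is a point, then $0\leq\zeta.E^2=-\alpha$. So $\alpha=0$, and all the assertions follow.

Let $C$ be a curve. Since $\zeta$ is admissible,
\[0\leq\zeta.E^2=y-x,\qquad 0\leq\zeta^2.E=\alpha(2x-y).\]
This proves b) if $\alpha>0$. If $\alpha=0$, then $\xi$ is nef, so $0\leq x\leq y=0$.

If $\Gamma\neq C$ is an irreducible curve with strict transform $\tilde\Gamma$, then $\xi.\Gamma=(\zeta+\alpha E).\tilde\Gamma\geq0$. Also $\xi.C\geq0$ by b). Thus $\xi$ is nef. Pullbacks of effective divisors are effective and $\xi.D.D'=\zeta.D.D'$, which proves c).

Finally, $\zeta.p(X)=\xi.p(Y)+(y-x)-2x$ and $\zeta^3=\xi^3-3\alpha^2x+\alpha^2y$. The other two formulas in d) are immediate.
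\end{proof}

\section{Proofs of the main results}\label{S:proofs}

The following lemma produces admissible classes. The equation $\zeta^2=0$ is due to Truong \cite{Tr}. The study of $\zeta|_E$ in Steps 1 and 2, which plays its rationality against the irrationality of $\lambda$, follows Lesieutre \cite{Le}.

\begin{lemma}\label{L:split}
Let $X\to Y$ be the blowup of one center, with exceptional divisor $E$. Let $f\in Aut(X)$ have positive entropy, and assume that $E$ is not $f$-periodic. Then the center is a curve and $\lambda_1(f)=\lambda_2(f)=:\lambda$.

Let $\ell$ be a fiber of the ruled surface $E$, and let $s\in N^1(E)$ be the class with $s^2=0$ and $s.\ell=1$. Put $a(D)=D.s$. Let $\zeta\neq0$ be a nef class with $f^*\zeta=\lambda\zeta$. Then $s$ is nef on $E$, $\zeta^2=0$, $\zeta.p(X)=0$, and there is a linear form $b$ on $N^1(X)$ such that
\begin{equation}\label{E:split}
\zeta.D.D'=a(D)b(D')+b(D)a(D').
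\end{equation}
Moreover $a\circ f^*=a$, $b\circ f^*=\lambda^{-1}b$, $a(E)=0$ and $b(E)=\zeta.\ell>0$. Both $a$ and $b$ are non-negative on effective divisors. In particular, $\zeta$ is admissible.
\end{lemma}
\begin{proof}
Put $\lambda=\lambda_1(f)$ and fix an ample class $A$. A nef eigenclass $\zeta\neq0$ for $\lambda$ exists by the Perron--Frobenius theorem for cones. Since $f^*$ fixes $p(X)$, we have $\zeta.p(X)=0$. Since $\lambda>1$ is an algebraic unit, $\lambda^m$ is irrational for $m\neq0$, and $\zeta$ is not a multiple of a rational class.

The prime divisors $E^{(m)}=(f^m)^*E$, $m\in\mathbb{Z}$, are distinct. Let $U\subset N^1(X)$ be their span. In Steps 1 and 2 we assume $\lambda\geq\lambda_2(f)$. Then $\lambda^2$ is not an eigenvalue of $f^*$ on $N_1(X)$, so $\zeta^2=0$.

Step 1. We claim that $\zeta.E\neq0$. Otherwise $\zeta.U=0$. A non-trivial integral relation among the $E^{(m)}$ gives non-zero effective divisors $D\equiv D'$ in $U$ without common components. Then $A.D^2=A.D.D'\geq0$. By (H2), $\zeta$ is a multiple of $D$, which is impossible.

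Thus $\zeta|_E$ is a non-zero nef class of square zero. So $E$ is not $\PP^2$, and $\zeta|_E=cs'$ with $c>0$ and $s'\in\{s,\ell\}$. In both cases $s'$ is a rational class.

Step 2. Applying $(f^{-m})^*$ to the number $\zeta.E.E^{(m)}$, we get
\[s'.E^{(m)}=\lambda^{-m}\,s'.E^{(-m)}.\]
Both intersection numbers are rational, so they vanish for $m\neq0$. By Cayley--Hamilton, $E$ is a linear combination of the $E^{(m)}$ with $m\geq1$. Hence $s'.E=0$ as well. Since $\ell.E=-1$, we conclude that $s'=s$, $c=\zeta.\ell$ and $a(E)=0$.

It follows that $q_\zeta$ vanishes on $U\times U$. By (H1), the space $U/(U\cap\ker q_\zeta)\cong\zeta.U$ has dimension at most $1$. Therefore $\zeta.U=\RR s\subset N_1(X)$. This line is $f^*$-invariant, and $s$ is rational and pseudo-effective, so $f^*s=s$. Thus $f^*$ acts on $U/(U\cap\ker q_\zeta)$ as multiplication by $\lambda^{-1}$. So $\lambda^{-1}$ is an eigenvalue of $f^*|_U$, and $\lambda_2(f)\geq\lambda$.

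Step 3. Steps 1 and 2 apply to at least one of $f$ and $f^{-1}$. Hence $\lambda_1(f)=\lambda_2(f)$, and so they apply to both. Applying them to $f^{-1}$, we find $0\neq D\in U$ with $f^*D=\lambda D$. As before, $D^2=\zeta.D=0$. By (H2), $\zeta$ is a multiple of $D$, so $\zeta\in U$.

Step 4. If $a(D)=0$, then $D|_E\in s^\perp=\RR s$, so $D^2.E=0$. The hyperplane $\ker a$ is $f^*$-invariant, so in fact $D^2.U=0$. By Step 3, $\zeta.D^2=0$. A quadratic form which vanishes on $\ker a$ is divisible by $a$, and this gives \eqref{E:split}. The formulas $b\circ f^*=\lambda^{-1}b$ and $b(E)=c$ follow from it.

We have $a(A)>0$, and $b(A)>0$ because $\zeta.A^2>0$. For $D$ effective and $m\in\mathbb{Z}$,
\[0\leq\zeta.(f^m)^*A.D=a(A)b(D)+\lambda^{-m}b(A)a(D).\]
Letting $m\to\pm\infty$ gives $b(D)\geq0$ and $a(D)\geq0$.
\end{proof}

A \emph{tower} over $X_0$ is a sequence of blowups $X_n\to\cdots\to X_0$, $n\geq1$, with centers $C_i\subset X_{i-1}$ and exceptional divisors $E_i\subset X_i$, together with an automorphism of $X_n$ of positive entropy for which $E_n$ is not periodic.

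If the last exceptional divisor of a blowup is periodic, then an iterate of the automorphism preserves it and its contracted curves, because a ruled surface has at most two rulings. This iterate descends by one step, with the same dynamical degrees. Hence, if $f$ has positive entropy and no iterate of $f$ descends to $X_0$, then an initial segment of the sequence of blowups is a tower. This applies to every $f$ of positive entropy when $X_0$ is Fano or has Picard number $1$, since then $Aut(X_0)$ fixes an ample class.

Given a tower, let $\zeta,a,b$ be as in Lemma \ref{L:split}. Let $\xi_i$ be the pushforward of $\zeta$ to $X_i$, so that $\xi_i=\xi_{i-1}-\alpha_iE_i$. By Lemma \ref{L:step}, all the $\xi_i$ are admissible. We write $x_i,y_i,\delta_i$ for the numbers of that lemma at the $i$-th step. We have $\alpha_n>0$, and $\xi_0=\zeta+\sum\alpha_iE_i$ is non-zero. Summing the formulas in Lemma \ref{L:step} d) gives, for $D\in N^1(X_0)$,
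\begin{equation}\label{E:sums}
\xi_0.p(X_0)=\sum_i\delta_i,\qquad \xi_0^3=\sum_i\alpha_i^2\delta_i,\qquad \xi_0^2.D=\sum_i\alpha_i^2\,D.C_i.
\end{equation}

\begin{lemma}\label{L:points}
Consider a tower over $X_0$. Let $H$ be the pullback of an ample class by a morphism $X_0\to\bar X_0$, and assume $\xi_0.H^2>0$. (This holds if $H$ is ample.) If $\alpha_i>0$, then $H.C_i>0$, and $C_i$ is disjoint from every prime divisor of $X_{i-1}$ which is mapped to a point of $\bar X_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:step} d) and the projection formula, $\zeta.E_i.D=\alpha_iD.C_i$ for $D\in N^1(X_{i-1})$. So $\zeta.E_i\neq0$, and Lemma \ref{L:hodge} a) gives $H.C_i>0$. If the prime divisor $D$ is mapped to a point, then $H.D=0$, so $\zeta.D=0$ by the same lemma. Hence $D.C_i=0$. Since $C_i\not\subset D$, they are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:constraint}]
We may assume that we have a tower, and we take $\xi=\xi_0$. The equality of the dynamical degrees is in Lemma \ref{L:split}. Since $f^*K_{X_n}=K_{X_n}$, we have $b(K_{X_n})=0$. The divisor $K_{X_n}-K_{X_0}-E_n$ is effective, so $b(K_{X_0})\leq-b(E_n)<0$. Thus $K_{X_0}$ is not pseudo-effective.

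For $H$ ample, \eqref{E:sums} and Lemma \ref{L:points} give $\xi^2.H\geq\alpha_n^2H.C_n>0$. As $\xi$ is admissible, this proves 1). Part 2) follows from \eqref{E:sums}, because $\delta_i\geq0$, and $\delta_i>0$ implies $\alpha_i>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rho1}, ``only if'' part]
By Theorem \ref{T:constraint}, $X_0$ is Fano, and we may take $\xi=c_1(X_0)$. Then $\xi^3>0$, so $c_1(X_0)^3>2c_1(X_0).c_2(X_0)=48$. The only Fano threefolds of Picard number $1$ with $c_1^3>48$ are $\PP^3$ and $Q$ \cite{IP}.
\end{proof}

For higher Picard numbers we compare the three sums in \eqref{E:sums}.

\begin{lemma}\label{L:planes}
Let $X_0$ be $\PP^1\times\PP^2$ or the blowup of $\PP^3$ along a line. Let $F$ be a fiber of the $\PP^2$-bundle $X_0\to\PP^1$, and let $h$ be the pullback of the hyperplane class of $\PP^2$ or $\PP^3$. For any tower over $X_0$ we can scale $\zeta$ so that $\xi_0=uF+h$ with $u\geq0$. Then $\alpha_i=1$ whenever $x_i>0$. If $h.C_1>0$, then either $F.C_1=1$ or $(F.C_1,h.C_1)=(0,1)$.
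\end{lemma}
\begin{proof}
The nef cone is spanned by $F$ and $h$, and $\xi_0^2\neq0$, so the scaling is possible. By \eqref{E:sums},
\begin{equation}\label{E:hor}
\sum_i\alpha_i^2\,F.C_i=1.
\end{equation}
If $F.C_i=0$, then $C_i$ lies over a point of $\PP^1$, so the class $F-E_i$ is effective. Intersecting it with $\zeta.h$ gives
\begin{equation}\label{E:ver}
\alpha_i\,h.C_i\leq1.
\end{equation}
If $\alpha_i>0$, then $(F+h).C_i>0$ by Lemma \ref{L:points}. So \eqref{E:hor} and \eqref{E:ver} show that $\alpha_i\leq1$ for all $i$.

The numbers $\xi_0^3$ and $\xi_0.p(X_0)$ are equal: both are $3u$ for the product, and both are $3u+1$ for the blowup of $\PP^3$. Hence $\sum(1-\alpha_i^2)\delta_i=0$, and $\alpha_i=1$ whenever $x_i>0$. If $h.C_1>0$ then $x_1>0$, and the last assertion follows from \eqref{E:hor} and \eqref{E:ver}.
\end{proof}

The threefolds 2-36 and 3-31 are the blowups at the vertex of the cones over the Veronese surface and over the quadric surface. Call a section of 2-36 \emph{positive} if it misses the exceptional section. If we blow up a smooth plane curve of degree $d\leq 2$ in a positive section, then the elementary transformation shows that the result is also the blowup of $\PP(\OO\oplus\OO(2-d))$ along a plane curve of degree $d$ in a section with normal bundle $\OO(d-2)$. This is 3-29 for $d=1$. For $d=2$ it is 3-22, the blowup of $\PP^1\times\PP^2$ along a conic in a fiber.

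\begin{lemma}\label{L:cones}
Let $X_0$ be $\PP^3$, $Q$, 3-31 or 2-36. Let $\bar X_0$ be $X_0$ in the first two cases and the cone in the other two, and let $H$ be its hyperplane class. For any tower over $X_0$ we can scale $\zeta$ so that $\xi_0=H$. Let $C_j$ be the first center which is not mapped to a point of $\bar X_0$. Then $j<n$ and $C_j$ misses the exceptional locus of $X_{j-1}\to\bar X_0$, so we may reorder the blowups to have $j=1$. After this:

a) For $\PP^3$, the curve $C_1$ is a line, a conic or a twisted cubic.

b) For $Q$ and 3-31, the curve $C_1$ is a line, $\xi_1=H-E_1$, and $x_i=0$ for $i>1$.

c) For 2-36, the curve $C_1$ is a line in a positive section.
\end{lemma}
\begin{proof}
For the cones, Lemma \ref{L:hodge} b) applied to the exceptional section shows that $\xi_0$ is a multiple of $H$. By Lemma \ref{L:points}, the index $j$ exists and $\alpha_i=0$ for $i<j$. So $x_j=H.C_j>0$ and $\alpha_j>0$, and the same lemma gives the disjointness. If $j=n$, then $\zeta^2.E_n=0$ gives $y_n=2x_n$. Then $\alpha_n$ and $\zeta=H-\alpha_nE_n$ are rational, which is impossible.

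Assume now $j=1$, and drop the index $1$. The number $m=H.p(X_0)$ equals $4,2,2,7$ in the four cases, and $x\leq\delta\leq m$. If $x=m$, the first two sums in \eqref{E:sums} give $H^3=\alpha^2x$, while the third gives $H^3\geq\alpha^2x+\alpha_n^2H.C_n>\alpha^2x$. Hence $x<m$.

a) The degree of $C$ is at most $3$. For a plane cubic, $\gamma=12$, and the lines in its plane show that $\alpha\leq1/3$. Then $\delta\geq5$, a contradiction.

b) Here $x=1$, so $C$ is a line and $\gamma=1$. Thus $\alpha=y\geq1$. Another line meeting $C$ shows that $\alpha\leq1$. So $\delta=2=m$, and the other $\delta_i$ vanish.

c) Let $d$ be the degree of $C$ with respect to the projection to $\PP^2$. Then $x=2d$, so $d\leq3$, and $\gamma=5d+2g(C)-2$. If $\delta=7$, then $\alpha=y/\gamma$ is rational, while \eqref{E:sums} gives $7\alpha^2=4$. So $\delta<7$, that is, $y>6d-7$.

Suppose that $C$ is a $d$-fold cover of a line, with $d\geq2$. By adjunction on $\mathbb{F}_2$ we have $g(C)=(d-1)^2$. The fibers show that $\alpha\leq1/d$, so $y\leq2d+1\leq6d-7$, a contradiction. Suppose that $C$ maps birationally to a singular cubic. The fiber over the singular point shows that $\alpha\leq1/2$, so $y\leq13/2$, again a contradiction.

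Therefore $C$ is embedded in $\PP^2$ by the projection. It is the graph of a section of $\OO_C(2)$, which extends to $\PP^2$. So $C$ lies in a positive section. The lines of this section show that $\alpha\leq2/d$, whence $y\leq2d+4$ and $d\leq2$. If $d=2$, then $X_1$ is 3-22. We would obtain a tower over $\PP^1\times\PP^2$ whose first center is a conic in a fiber, contrary to Lemma \ref{L:planes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:first}]
An initial segment of $X\to X_0$ is a tower, and Lemma \ref{L:cones} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fano}, ``only if'' part]
Let $Y$ belong to one of the other $77$ families, and suppose that there is a tower over $Y$. If $Y$ is itself a blowup of some $X_0$, we obtain a tower over $X_0$ which begins with the centers of $Y\to X_0$. Disjoint centers may be taken in any order. We use the descriptions of the families in the tables of \cite{MM,IP,Fa}.

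Case 1 (26 families). The families 1-1 to 1-15 are excluded by Theorem \ref{T:rho1}. So are their blowups 2-1, 2-3, 2-5, 2-10, 2-11, 2-14, 2-16, 2-19, 2-20, 2-22, 2-26.

Case 2 (26 families). Here $X_0$ is $\PP^3$ or $Q$. Theorem \ref{T:first} excludes the following.
\begin{itemize}
\item 2-4, 2-9, 2-12, 2-15, 2-25, 2-28, 3-6, 3-11, 3-14: we have $X_0=\PP^3$, and the first curve can be taken of positive genus.
\item 3-16, 3-23, 3-30: we have $X_0=\PP^3$, and the curve passes through the point blown up before it.
\item 2-7, 2-13, 2-17, 2-21, 2-23, 2-29, 3-10, 3-15, 4-4, 5-1: we have $X_0=Q$, and the first curve can be taken of degree at least $2$.
\end{itemize}
For 4-9, 4-12 and 5-2 we can take $C_1$ to be a line in $\PP^3$ and $C_2$ a fiber of $E_1\to C_1$. Then $x_2=\alpha_1>0$, so $\alpha_2>0$, contrary to Lemma \ref{L:points}. For 3-20, the centers $C_1,C_2$ are disjoint lines in $Q$. Then $x_2=1$, contrary to Lemma \ref{L:cones} b).

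Case 3 (8 families). For 3-3, 3-5, 3-8, 3-21, 3-22, 4-5 we can take $X_0=\PP^1\times\PP^2$, with $(F.C_1,h.C_1)$ equal to
\[(4,4),\quad(5,2),\quad(4,2),\quad(2,1),\quad(0,2),\quad(2,1).\]
For 3-12 and 3-18 we can take $X_0$ to be the blowup of $\PP^3$ along a line, with $(F.C_1,h.C_1)=(3,3)$ and $(2,2)$. All of these contradict Lemma \ref{L:planes}.

Case 4 (2 families). The threefolds 3-9 and 4-2 are blowups of 2-36 and 3-31 along curves of positive genus which miss the exceptional section. They contradict Lemma \ref{L:cones}.

Case 5 (8 families). Let $X_0$ be $(\PP^1)^3$ or $W=\PP(T_{\PP^2})$, which is 2-32. By \eqref{E:bundle}, $p(X_0)=0$, so all the $x_i$ vanish.

The threefolds 4-1, 4-3, 4-6, 4-8, 4-13 are blowups of $(\PP^1)^3$ along curves of degrees $(2,2,2)$, $(1,1,2)$, $(1,1,1)$, $(0,1,1)$, $(1,1,3)$. Then $x_1=0$ forces $\xi_0^2=0$. The threefolds 3-7, 3-13, 4-7 are blowups of $W$ along a curve of degree $(3,3)$, a curve of degree $(2,2)$, and two disjoint curves of degrees $(1,0)$ and $(0,1)$. Here we get $\xi_0=0$. Both conclusions contradict Theorem \ref{T:constraint}.

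Case 6 (7 families). There remain 2-2, 2-6, 2-8, 2-18, 3-1, 3-2, and the blowup 3-4 of 2-18. We show that the first six have no class $\xi$ as in Theorem \ref{T:constraint}. Each double cover below has the same Picard number as its base, so its nef classes are pullbacks of nef classes.

The threefolds 2-2 and 2-18 are double covers of $\PP^1\times\PP^2$ with $L=F+2h$ and $L=F+h$. Thus $p=-9h^2-12F.h$ and $p=-6F.h$. A nef class $\xi$ with $\xi.p\geq0$ is a multiple of $F$, so $\xi^2=0$.

The threefolds 3-1 and 2-6(b) are double covers of $(\PP^1)^3$ and $W$ with $L$ ample, so $p=-3L^2$. The threefold 2-6(a) is a divisor of degree $(2,2)$ in $\PP^2\times\PP^2$. Its nef cone is spanned by the two hyperplane classes $h_1,h_2$, and $p=-h_1^2-8h_1.h_2-h_2^2$. The threefold 2-8 is a double cover of 2-35 with $L=2H-E$, where $E$ is the exceptional plane. Its nef cone is spanned by $H$ and $H-E$, and $p=-8H^2+E^2$. In these four cases $p$ is negative on every non-zero nef class.

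Finally let $Y$ be in the family 3-2. Let $P=\PP(\OO\oplus\OO(-1,-1)^{\oplus2})$ over $\PP^1\times\PP^1$, with tautological class $L$. Let $F_1,F_2$ be the pullbacks of the rulings, and put $M=L+F_1+F_2$, which is nef. Then $Y\in|2M+F_2|$, and the intersection $D$ of $Y$ with the member of $|L|$ is irreducible. The toric boundary divisors of $P$ have classes $F_1,F_1,F_2,F_2,L,M,M$. Hence on $Y$ we have
\[p(Y)=D^2-2M^2-4M.F_2,\qquad M^2.F_2=2.\]
The member of $|L|$ is $(\PP^1)^3$, with factors given by $F_1,F_2,M$. So $D\cong\PP^1\times\PP^1$, with rulings $F_1|_D$ and $M|_D$, and $F_2|_D=2M|_D$. Thus $-D|_D=(F_1+M)|_D$ is ample. The classes $F_1,F_2,M$ form a basis of $N^1(Y)$, so Lemma \ref{L:hodge} b) gives $\xi=t(2M-F_2)$. Here $4t=\xi.M.F_2\geq0$, so $t>0$. Then $\xi.p(Y)\leq-4\xi.M.F_2<0$, a contradiction.
\end{proof}

\section{Examples}\label{S:examples}

We now show that every member of the $28$ families has a blowup with an automorphism of positive entropy. This completes the proofs of Theorems \ref{T:rho1} and \ref{T:fano}.

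\subsection{A general construction}
We use the following result of Blanc \cite[Theorem 6, Proposition 12 and Section 6]{Bl}. Let $B\subset\PP^2$ be a smooth cubic. A general point $o\in B$ defines a birational involution of $\PP^2$ which preserves the lines through $o$ and fixes $B$ pointwise. Its base points are $o$ and the four other points of $B$ whose tangent lines pass through $o$. Three such involutions lift to automorphisms of the blowup $S$ of their $15$ base points, and they generate the free product $G=\mathbb{Z}/2*\mathbb{Z}/2*\mathbb{Z}/2$.

\begin{lemma}\label{L:lift}
Let $Y$ be a threefold, $\phi:Y\to\PP^2$ a morphism, and $\Sigma$ a finite subset of a smooth cubic $B$. Assume that over $\PP^2\setminus\Sigma$ the map $\phi$ is a $\PP^1$-bundle having a section with trivial normal bundle. Then the blowup of $Y$ along $15$ suitable fibers has an automorphism of positive entropy.
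\end{lemma}
\begin{proof}
Take $S$ and $G$ as above, with the $15$ points distinct and outside $\Sigma$. We regard $\Sigma$ as a subset of $S$, with ideal sheaf $\mm$, and put $S^0=S\setminus\Sigma$. The threefold $X=Y\times_{\PP^2}S$ is the blowup of $Y$ along $15$ fibers. Over $S^0$ it is the projectivization of an extension
\[0\to\OO\stackrel{e}{\to}\mathcal{E}\to\OO\to0.\]
The bundle $\mathcal{E}$ has a reflexive, hence locally free, extension to $S$, which we still denote by $\mathcal{E}$. Put $P=\PP(\mathcal{E})$.

We will use repeatedly that a homomorphism from a non-abelian free group to a solvable or finite group has a non-abelian free kernel.

Step 1. Let $G_k\subset G$ be the kernel of the action on $\OO_S/\mm^k$. The group $G$ fixes each $z\in\Sigma$ and the tangent line to $B$ at $z$. So it acts on $\mm/\mm^2$ through a solvable group. The subgroup $G_2$ acts unipotently on $\OO_S/\mm^k$. Hence $G/G_k$ is solvable, and $G_k$ contains a non-abelian free group.

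Step 2. Since $H^1(S,\OO)=0$, there is a $G$-equivariant injection
\[H^1(S^0,\OO)\hookrightarrow H^2_\Sigma(S,\OO)=\varinjlim_j\,(\omega_S/\mm^j\omega_S)^*,\]
where the equality is local duality. The group $G_{j+1}$ acts trivially on $\omega_S/\mm^j\omega_S$. So $G_k$ fixes the class of our extension for some $k\geq2$. Each element of $G_k$ then lifts to a bundle automorphism of $\mathcal{E}|_{S^0}$ which preserves $e$, and this lift extends to $S$ by Hartogs' theorem. Lifting free generators, we obtain an action on $\mathcal{E}$ of a non-abelian free subgroup $\Lambda\subset G_k$.

At $z\in\Sigma$, the leading term of $e$ is a non-zero $\Lambda$-invariant element of $(\mm_z^j/\mm_z^{j+1})\otimes\mathcal{E}(z)$ for some $j$. As $\Lambda$ acts trivially on the first factor, it fixes a non-zero vector of the two-dimensional fiber $\mathcal{E}(z)$. So it acts on $\mathcal{E}/\mm\mathcal{E}$ through a solvable group. As in Step 1, for every $N$ there is then a non-abelian free subgroup $\Lambda_N\subset\Lambda$ acting trivially on $\OO_S/\mm^N$ and on $\mathcal{E}/\mm^N\mathcal{E}$. It acts trivially on $\OO_P/I^N$, where $I=\mm\OO_P$.

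Step 3. The birational map $P\dashrightarrow X$ is an isomorphism over $S^0$. So its graph $\hat X$ is the blowup of an ideal $J\subset\OO_P$ whose zero set lies over $\Sigma$. Choose $N$ with $I^N\subset IJ$. Then $\Lambda_N$ preserves $J$ and acts trivially on $J/IJ$. Hence $\Lambda_N$ acts on $\hat X$ and fixes every point lying over $\Sigma$. In particular it permutes the fibers of $\hat X\to X$. Since $X$ is normal, $\Lambda_N$ acts on $X$ by automorphisms, compatibly with $X\to S$.

Step 4. As $N^1(S)$ embeds equivariantly in $N^1(X)$, it remains to find an element of $\Lambda_N$ with spectral radius greater than $1$ on $Pic(S)$. The action on $Pic(S)$ is faithful, since an element acting trivially comes from a linear map fixing $B$ pointwise.

Suppose that all spectral radii are $1$. Consider the non-abelian free subgroup of $\Lambda_N$ acting trivially on $Pic(S)/3$. If $\theta$ is an eigenvalue of one of its elements, then $(\theta-1)/3$ is an algebraic integer all of whose conjugates have modulus less than $1$. So $\theta=1$. The subgroup is therefore unipotent, and hence nilpotent by Kolchin's theorem. This is a contradiction.
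\end{proof}

Nothing is assumed in Lemma \ref{L:lift} about the fibers over $\Sigma$. The set $\Sigma$ lies on a smooth cubic if it has at most three points. The same is true if its blowup is a del Pezzo surface, by taking the image of a smooth anticanonical curve.

\subsection{Products and the family 4-11}
Let $T\neq\PP^1\times\PP^1$ be a del Pezzo surface. Lemma \ref{L:lift} applies to the map $\PP^1\times T\to T\to\PP^2$. It also applies to 4-11, which is $\PP^1\times\PP^2$ modified over one point of $\PP^2$. The threefold $(\PP^1)^3$ has 4-10 as a blowup. This accounts for $11$ families.

\subsection{The families 1-16, 2-30, 2-31, 3-19 and 3-31}
For $\epsilon\in\{0,1\}$ consider the quadric
\[z_0z_3+z_1z_4+\epsilon z_2^2=0\]
in $\PP^4$. It is $Q$ for $\epsilon=1$ and the cone over the quadric surface for $\epsilon=0$. Blow up the line $z_2=z_3=z_4=0$, and project from it to $\PP^2$. Writing $z_i=wt_i$ for $i=2,3,4$, the equation becomes $z_0t_3+z_1t_4+\epsilon wt_2^2=0$.

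Outside the point $t_3=t_4=0$ this is a $\PP^1$-bundle, and the exceptional divisor $E=\{w=0\}$ is the section $[z_0:z_1]=[t_4:-t_3]$. The hyperplane bundles $H$ of $\PP^4$ and $h$ of $\PP^2$ agree on this section. Since $E\sim H-h$, its normal bundle is trivial.

For $\epsilon=0$ the vertex lies over the excluded point, so Lemma \ref{L:lift} applies after blowing up the vertex. This gives 3-31. For $\epsilon=1$ we get $Q$ and 2-31. The threefolds 2-30 and 3-19 are the blowups of $Q$ at one and two points. We choose the line away from these points and add their images to $\Sigma$, which then has at most three points.

\subsection{The families 2-24, 2-27, 2-32, 3-17, 3-24 and 3-25}
Apart from 3-24, these threefolds have the form $\PP(\mathcal{V})$ for a globally generated rank $2$ bundle $\mathcal{V}$ on $T=\PP^2$ or $T=\PP^1\times\PP^1$, shown in the table below. This holds for every smooth member. Indeed, 2-24, 2-32 and 3-17 are divisors $\sum_{i=0}^2z_ir_i=0$ in $\PP^2\times T$. At a common zero of the $r_i$, their three differentials would be linearly dependent, and the divisor would be singular.

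A general section of $\mathcal{V}$ vanishes transversally at $k=c_2(\mathcal{V})$ points. Their ideal sheaf, twisted by $\det\mathcal{V}$, is globally generated. Hence no three of them are collinear if $T=\PP^2$, and no two lie on a ruling if $T=\PP^1\times\PP^1$. Let $T'$ be the blowup of these points, together with two more general points for 2-32, and one more general point for 2-27 and 2-24. Then $T'$ is a del Pezzo surface.

Let $e_1,e_2,\ldots$ be the exceptional curves, the first $k$ lying over the zeros. On $T'$ the bundle $\mathcal{V}$ contains $\OO(e_1+\cdots+e_k)$ as a subbundle. So the blowup $Y=\PP(\mathcal{V})\times_TT'$ of $\PP(\mathcal{V})$ has a section over $T'$ with normal bundle
\[\mathcal{N}=c_1(\mathcal{V})-2(e_1+\cdots+e_k).\]
For $T=\PP^2$ put $l_{ij}=h-e_i-e_j$. For $T=\PP^1\times\PP^1$, with rulings $F_1,F_2$, put $m_i=F_i-e_1$.
\[
\begin{array}{c|c|c|c|c}
 &\mathcal{V}&k&\mathcal{N}&\text{curves to contract}\\ \hline
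\text{3-25}&\OO(1,0)\oplus\OO(0,1)&1&m_1+m_2&m_1,m_2\\
\text{3-17}&\OO^{3}/\OO(-1,-1)&2&m_1+m_2-2e_2&m_1,m_2,e_2\\
\text{2-32}&\OO^{3}/\OO(-1)&1&l_{12}+l_{13}-l_{23}&l_{12},l_{13},l_{23}\\
\text{2-27}&\OO^{4}/\OO(-1)^{2}&3&2l_{12}-2e_3&l_{12},l_{14},l_{24},e_3\\
\text{2-24}&\OO^{3}/\OO(-2)&4&2l_{12}-2e_3-2e_4&l_{12},l_{15},l_{25},e_3,e_4
\end{array}
\]
The last column lists $\rho(T')-1$ disjoint $(-1)$-curves. Contracting them gives a morphism $T'\to\PP^2$, and $\mathcal{N}$ is trivial on their complement. So Lemma \ref{L:lift} applies to $Y\to T'\to\PP^2$. In the case of 2-32, the threefold $Y$ is also a blowup of 3-24.

\subsection{The families 1-17, 2-33, 2-35, 2-36, 3-26 and 3-29}
The threefold $Y$ just constructed for 3-25 is a blowup of $\PP^3$ and of 2-33, and its set $\Sigma$ has two points. Blow up a general point of $Y$, and then a line in the new exceptional plane. This adds one point to $\Sigma$, so Lemma \ref{L:lift} still applies. The resulting threefold is a blowup of each of 2-35, 3-26 and 3-29. Finally, 3-29 is a blowup of 2-36, as noted before Lemma \ref{L:cones}.

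\section{An application to invariant fibrations}\label{S:application}

We keep the notation of Section \ref{S:proofs}.

\begin{lemma}\label{L:rational}
For every tower over a Fano threefold, $s$ is the class of a smooth rational curve in $X_n$ with trivial normal bundle.
\end{lemma}
\begin{proof}
It suffices to show that $a(c_1(X_n))>0$. Indeed, since $E_n.s=0$, adjunction then gives $2g(C_n)-2=K_{E_n}.s<0$. So $E_n$ is a Hirzebruch surface on which $s$ is nef, that is, $E_n\cong\PP^1\times\PP^1$ and $s$ is a ruling. Its normal bundle in $X_n$ is an extension of $\OO$ by $\OO$, hence trivial.

Comparing eigenvalues gives $a(\zeta)=b(\zeta)=0$. Thus $a(\xi_j)=\sum_{i>j}\alpha_ia(E_i)$, and $b(\xi_j)\geq\alpha_nb(E_n)>0$ for $j<n$. By \eqref{E:split},
\begin{equation}\label{E:a}
\alpha_ix_i=\zeta.\xi_{i-1}.E_i\geq b(\xi_{i-1})\,a(E_i).
\end{equation}
So $a(E_i)>0$ implies that $C_i$ is a curve with $\alpha_i>0$ and $x_i>0$. We first treat two cases.

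Case 1: for some $j<n$, the class $\xi_j$ is pulled back from a surface by a morphism whose general fiber is $\PP^1$. Then $0=\xi_j^3=2a(\xi_j)b(\xi_j)$. So $a(\xi_j)=0$, and $a(E_i)=0$ for $i>j$. Therefore
\[b(\xi_j)\,a(c_1(X_n))=b(\xi_j)\,a(c_1(X_j))=\xi_j^2.c_1(X_j).\]
This is positive, since $\xi_j^2$ is non-zero and hence a positive multiple of the fiber.

Case 2: $X_0$ is as in Lemma \ref{L:planes}. By that lemma and \eqref{E:a}, $\alpha_i=1$ whenever $a(E_i)>0$. Hence $a(c_1(X_n))=a(c_1(X_0)-\xi_0)$. We have $a(F)b(F)=0$ because $F^2=0$, and $\zeta.F.h=1$. Also $c_1(X_0)$ is $3h+2F$ or $3h+F$. If $a(F)=0$, then $a(c_1(X_0)-\xi_0)=2a(h)>0$. If $b(F)=0$, then $b(h)>0$, and for both threefolds \eqref{E:split} gives
\[6\,b(h)\,a(c_1(X_0)-\xi_0)=\xi_0.c_1(X_0)^2-3\xi_0^3=12.\]

We now reduce to these cases, by changing the bottom of the tower while keeping its last blowup. By Theorem \ref{T:fano}, after blowing down we may assume that $X_0$ is one of
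\[\PP^1\times\PP^2,\quad (\PP^1)^3,\quad W,\quad \text{2-24},\quad Q,\quad \text{3-31},\quad \PP^3,\quad \text{2-36}.\]
The first is in Case 2. For $(\PP^1)^3$ and $W$ we have $p=0$, so $\xi_0^3=0$ and we are in Case 1. For 2-24, and also for 2-27, formula \eqref{E:bundle} shows that $p$ is a negative multiple of the fiber $\ell$. So $\xi_0.\ell=0$, which is Case 1. For $Q$ and 3-31, Lemma \ref{L:cones} b) gives Case 1 with $j=1$.

For $\PP^3$, Lemma \ref{L:cones} a) shows that $X_1$ is 2-33, 2-27 or 2-30. The first two have been treated, and the third is a blowup of $Q$. For 2-36, Lemma \ref{L:cones} c) shows that $X_1$ is 3-29, which is a blowup of $\PP^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:structure}]
By Theorem \ref{T:rho1}, the starting threefold is Fano. Let $X\to X_n$ be the partial blowdown on which an iterate of $f$ defines a tower. The curve of Lemma \ref{L:rational} is a smooth point of a two-dimensional component $T$ of the Hilbert scheme of $X_n$. Let $T^0\subset T$ be the open set of smooth rational curves with trivial normal bundle. Let $\mathcal{C}\to T$ be the closure of the universal family over $T^0$. The evaluation map $\mathrm{ev}:\mathcal{C}\to X_n$ is surjective and generically finite.

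Step 1. Let $R\subset T$ be an irreducible curve meeting $T^0$, and let $D_R$ be the irreducible surface swept out by the curves of $R\cap T^0$. On a resolution of the family over $R$, the nef class $\zeta$ has degree zero on the fibers. By the Hodge index theorem it is a multiple of a fiber. So $\zeta.D_R$ is a multiple of $s$. The forms $a$ and $b$ are independent, so \eqref{E:split} gives $D_R.s=0$.

Step 2. Let $z\in X_n$ be a general point, lying on the curve $\Gamma_t$ with $t\in T^0$. Let $\Gamma$ be any irreducible curve of class $s$ through $z$. Since $\mathrm{ev}$ is finite near $z$, only finitely many curves of $\mathcal{C}$ are mapped onto $\Gamma$. By Step 1, $\Gamma\subset D_R$ for every $R$ through $t$. So each such $R$ contains the image in $T$ of one of these finitely many curves. For general $R$, this is possible only if that curve is the fiber over $t$. Hence $\Gamma=\Gamma_t$. In particular $\mathrm{ev}$ is birational.

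Step 3. A general $\Gamma_t$ avoids any given subset of codimension $2$. So it lifts to $X$ with trivial normal bundle, and these lifts determine a component $T_X$ of the Hilbert scheme of $X$, birational to $T$.

Let $\zeta_\pm\neq0$ be nef classes on $X$ with $f^*\zeta_\pm=\lambda_1(f)^{\pm1}\zeta_\pm$. They are pulled back from $X_n$, because an iterate of $f^*$ preserves $N^1(X_n)$ and fixes the exceptional classes of $X\to X_n$. We have $a(\zeta_-)=0$. By \eqref{E:split} and (H2), the $f^*$-invariant class $\zeta_+.\zeta_-$ is then a non-zero multiple of $s$. So $f$ itself preserves the class $s$, and by Step 2 it preserves $T_X$.

The induced automorphism of $T_X$ lifts to an automorphism $g$ of the minimal resolution $S$ of its normalization. We obtain $\phi:X\dashrightarrow S$, with rational fibers and $\phi\circ f=g\circ\phi$. The surface $S$ is rational, since $X$ is rationally connected. The product formula of Dinh--Nguyen \cite{DN} says that $\lambda_1(f)$ is the maximum of $\lambda_1(g)$ and the first relative dynamical degree. The latter is $1$, since $f$ maps general fibers isomorphically to fibers. As $\lambda_1(f)=\lambda_2(f)$, we conclude that $h_{top}(f)=h_{top}(g)$.
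\end{proof}

\end{document}
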